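\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Lthm}{Theorem}
\renewcommand{\theLthm}{\Alph{Lthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\LL}{\mathbb{L}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Nowhere vanishing one-forms on $p$-adic and non-K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

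\maketitle

\section{Introduction}

Popa and Schnell \cite{PS14} proved that a smooth complex projective variety of general type carries no holomorphic one-form without zeros. More generally, consider the following condition on a manifold $X$ of dimension $n$:
\[
\text{$X$ has $g\ge 1$ one-forms $\omega_1,\dots,\omega_g$ that are pointwise linearly independent (PLI).} \tag{$\ast$}
\]
For projective $X$, they showed that $(\ast)$ implies
\begin{equation}\label{eq:PS}
\kappa(X)\le n-g.
\end{equation}
Chen, Church and Hao \cite{CCH25} classified the case of equality. Assuming good minimal models, Church \cite{Chu24} and Hao--Wang--Zhang \cite{HWZ24} treated the other nonnegative Kodaira dimensions, and Pietig \cite{Pie26} extended the theory to compact K\"ahler manifolds. These results depend on the Albanese map and on a substantial amount of K\"ahler Hodge theory: mixed Hodge modules in \cite{PS14}, and Simpson's theorem on jump loci in \cite{Vil22, Pie26}. On the other hand, the existence of a one-form without zeros is not equivalent to its topological counterpart, a fibration over the circle \cite{CKSW26}. What, then, is really responsible for \eqref{eq:PS}, and how far beyond K\"ahler geometry does it hold?

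We show that the only Hodge-theoretic input needed is the degeneration of the logarithmic Hodge--de Rham spectral sequence. This is available for proper $p$-adic analytic spaces, which in general are not algebraic, have no polarization, and do not satisfy Hodge symmetry.

\begin{Lthm}\label{thm:padic}
Let $X$ be a connected smooth proper rigid analytic space of dimension $n$ over a finite extension of $\Q_p$. If $X$ satisfies $(\ast)$, then $\kappa(X)\le n-g$.

More generally, if $L\subset\Omega^r_X$ is an invertible subsheaf with $\omega_i\wedge L=0$ for all $i$, then
\[
\kappa(L)\le r-g.
\]
Both statements also hold for compact K\"ahler manifolds.
\end{Lthm}

The second inequality contains \eqref{eq:PS} as the case $L=K_X$, and it improves Bogomolov's inequality $\kappa(L)\le r$ \cite{Bog79} by exactly $g$. For projective varieties, the argument gives a short proof of \eqref{eq:PS}.

On an arbitrary compact complex manifold the spectral sequence need not degenerate, and holomorphic one-forms need not even be closed. We can nevertheless control all morphisms to manifolds of general type.

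\begin{Lthm}\label{thm:fibers}
Let $X$ be any compact complex manifold of dimension $n$ satisfying $(\ast)$, and let $f\colon X\to S$ be a surjective holomorphic map to a smooth projective variety of general type. Then there is a dense Zariski open set $U\subset S$ over which $f$ is a submersion and the $\omega_i$ restrict to PLI forms on every fiber. In particular $\dim S\le n-g$. If equality holds, then over $U$ the map $f$ is a holomorphic fiber bundle whose fibers have trivial tangent bundle.
\end{Lthm}

From this we obtain \eqref{eq:PS}, together with a counterpart of the structure theorem of \cite{CCH25}, for every compact complex manifold with a smooth Iitaka fibration. Abelian varieties are now replaced by compact quotients of complex Lie groups.

\begin{Lthm}\label{thm:structure}
Let $X$ be a compact complex manifold of dimension $n$ satisfying $(\ast)$. Suppose that $K_X^{m}\cong f^*L$ for some $m\ge1$, where $f\colon X\to S$ is a submersion with connected fibers onto a smooth projective variety and $L$ is ample. Then $\kappa(X)\le n-g$. If equality holds, then $f$ is a holomorphic fiber bundle, and its fibers are the orbits of a locally free holomorphic action of a $g$-dimensional complex Lie group on $X$.
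\end{Lthm}

These theorems fall short of the statement one would most like over $\C$. We do not prove \eqref{eq:PS} for all compact complex manifolds, and in particular we do not treat singular Iitaka fibers in the non-K\"ahler case. The $p$-adic result has no such restriction.

Several ideas come from earlier work. The use of the exact Koszul complex of a one-form against a vanishing theorem appears in \cite{Zha97, HK05}. Comparing $X$ with a cyclic cover defined by a pluricanonical form is the method of \cite{VZ01, PS14}, and deriving vanishing from degeneration is the method of \cite{EV92}. Our argument differs in two ways. First, we treat all $g$ forms at once and map the resulting complex directly to logarithmic forms on a cover, so that the Albanese map is never needed. Second, for Theorem~\ref{thm:fibers} we convert tangencies between the forms and the fibers into a multivalued one-form on the projective base. This form may have poles, but they turn out to be harmless.

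\textbf{Conventions.} Complex manifolds are connected unless stated otherwise. A \emph{rigid space} is a rigid analytic space over a finite extension of $\Q_p$. The Iitaka dimension $\kappa(L)$ is the largest dimension of the image of a map given by $|L^m|$, and is $-\infty$ if all these systems are empty. For rigid spaces we use the standard theory of coherent cohomology, namely finiteness, formal functions and GAGA (see \cite{Kie67, Bos14}), as well as Serre duality \cite{Bey97} and resolution of singularities \cite{Tem18}.

\section{PLI one-forms}

Let $X$ be a complex manifold or a smooth rigid space satisfying $(\ast)$. Let $W$ be the vector space with basis $\omega_1,\dots,\omega_g$, so that $W\otimes\O_X$ is a subbundle of $\Omega^1_X$. Put $\theta=\omega_1\wedge\dots\wedge\omega_g$ and
\[
I^r=\{\beta\in\Omega^r_X : \omega_i\wedge\beta=0\text{ for all } i\}.
\]
For $a\ge0$, consider the complex of Eagon--Northcott type
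\begin{equation}\label{eq:EN}
\cK=\big[\Sym^aW\otimes\O_X\to\Sym^{a-1}W\otimes\Omega^1_X\to\dots\to\Omega^a_X\big]
\end{equation}
in degrees $0,\dots,a$. Its differential is $P\otimes\alpha\mapsto\sum_i\frac{\partial P}{\partial\omega_i}\otimes(\omega_i\wedge\alpha)$.

\begin{lemma}\label{lem:EN}
If $r<g$, then $I^r=0$. If $r=g+a$ with $a\ge 0$, then $\theta\wedge(-)\colon\Omega^a_X\to I^r$ makes $\cK$ a resolution of the vector bundle $I^r$. It remains a resolution after any pullback.
\end{lemma}

\begin{proof}
Locally write $\Omega^1_X=(W\otimes\O_X)\oplus Q$. Then $I^r=\theta\wedge\bigwedge^{r-g}Q$. The complex $\cK$ is the direct sum, over $0\le b\le a$, of $\bigwedge^bQ$ tensored with the weight $a-b$ part of the polynomial de Rham complex $\Sym^\bullet W\otimes\bigwedge^\bullet W$. In characteristic zero the parts of positive weight are exact. What remains is $\bigwedge^aQ$ in degree $a$, which maps isomorphically onto $I^r$. Finally, a bounded exact complex of vector bundles stays exact under pullback.
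\end{proof}

The next lemma is our means of passing from a non-K\"ahler manifold to a projective one. We say that a smooth projective variety $S$ carries a \emph{multivalued form without zeros} if there are
\begin{itemize}
\item a generically finite surjection $\pi\colon Y\to S$ from a smooth projective variety,
\item a globally generated line bundle $N$ and a divisor $P\ge0$ on $Y$, and
\item a nowhere vanishing section $\xi$ of $\pi^*\Omega^1_S\otimes N(P)$,
\end{itemize}
such that the image of $\xi$ in $\Omega^1_Y\otimes N(P)$ lies in $\Omega^1_Y\otimes N$. Such data can be pulled back along any generically finite surjection $Y'\to Y$ from a smooth projective variety.

\begin{lemma}\label{lem:polar}
Let $X$ be a compact complex manifold satisfying $(\ast)$, and let $f\colon X\to S$ be a surjective holomorphic map to a smooth projective variety of dimension $s\ge1$. Then at least one of the following holds:
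\begin{enumerate}[label={\upshape(\roman*)}]
\item over a dense Zariski open subset of $S$, the map $f$ is a submersion and the $\omega_i$ are PLI on every fiber;
\item $S$ carries a multivalued form without zeros.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\PP(W)$ be the space of lines in $W$. By $(\ast)$, the tautological section $\tilde\omega$ of $\Omega^1_X\boxtimes\O(1)$ on $X\times\PP(W)$ has no zeros. Let $\mathbf P\to S\times\PP(W)$ be the bundle of lines in $(\Omega^1_S\boxtimes\O(1))\oplus\O$, and write its points as $[\xi:c]$. Consider the compact analytic set
\[
\Sigma=\{(x,[\xi:c])\in X\times_S\mathbf P : df_x^*(\xi)=c\,\tilde\omega_x\}.
\]
On $\Sigma$ we have $\xi\neq0$ everywhere, because $\tilde\omega$ has no zeros. Over the regular values of $f$ we also have $c\neq0$.

The image of $\Sigma$ in $S$ is Zariski closed, by the theorems of Remmert and Chow. It consists of the critical values of $f$, together with the regular values over which the $\omega_i$ fail to be PLI on the fiber. If this image is not $S$, then (i) holds.

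Suppose that $\Sigma$ maps onto $S$. Its image in the projective variety $\mathbf P$ is algebraic, so it contains an irreducible $s$-dimensional subvariety $Y_0$ mapping onto $S$. Choose an irreducible component $M_0$ of the preimage of $Y_0$ in $\Sigma$ that maps onto $Y_0$. Resolving singularities and indeterminacies, we obtain a surjective holomorphic map $\psi\colon M\to Y$ of compact manifolds lying over $M_0\to Y_0$, with $Y$ projective. Let $\pi\colon Y\to S$ and $e\colon M\to X$ be the induced maps, so that $f\circ e=\pi\circ\psi$. Let $N$ be the pullback of $\O_{\PP(W)}(1)$ to $Y$.

Now consider the tautological line subbundle of $(\pi^*\Omega^1_S\otimes N)\oplus\O_Y$. Its projection $c$ to $\O_Y$ is not identically zero, so it identifies the subbundle with $\O_Y(-P)$ for some $P\ge0$. The other projection is then a nowhere vanishing section $\xi$ of $\pi^*\Omega^1_S\otimes N(P)$.

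Let $\xi_Y$ be the induced $N$-valued meromorphic one-form on $Y$. By the equation defining $\Sigma$, the form $\psi^*\xi_Y$ is the image of $\tilde\omega$ under $e^*\Omega^1_X\to\Omega^1_M$. It is therefore holomorphic. Every prime divisor of $Y$ is dominated by a prime divisor of $M$. At a general point of the latter, $\psi$ has the local form $(x_1^k,x_2,\dots,x_s)$, and under such a map a form with a pole along the divisor pulls back to a form with a pole. Hence $\xi_Y$ is holomorphic, and (ii) holds.
\end{proof}

\section{Vanishing on Covers}

In this section, a \emph{proper manifold} is either a smooth proper rigid space or a compact K\"ahler manifold. In both settings, a manifold with a projective morphism to a proper manifold is again one. The following is the only result from Hodge theory that we need for Theorems~\ref{thm:padic} and~\ref{thm:fibers}.

\begin{theorem}\label{thm:degeneration}
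Let $Z$ be a proper manifold and $E$ a reduced simple normal crossing divisor. The spectral sequence
\[
E_1^{j,q}=H^q(Z,\Omega^j_Z(\log E))\Longrightarrow\HH^{j+q}(Z,\Omega^\bullet_Z(\log E))
\]
degenerates at $E_1$.
\end{theorem}

In the K\"ahler case this is Deligne's theorem \cite{Del71}. In the rigid case it is due to Scholze \cite{Sch13} for $E=0$, and to Li--Pan \cite{LP19} and Diao--Lan--Liu--Zhu \cite[\S3.2]{DLLZ23} in general.

\begin{lemma}[{cf.\ \cite[\S\S2--4]{EV92}}]\label{lem:vanishing}
Let $Z$ be a proper manifold of pure dimension $n$, possibly disconnected. Let $\varphi\colon Z\to\PP^\ell$ be a morphism and $H\subset\PP^\ell$ a hypersurface. Suppose that $E=\varphi^{-1}(H)_{\mathrm{red}}$ is a simple normal crossing divisor and that the fibers of $\varphi$ over $\PP^\ell\setminus H$ have dimension at most $d$. Then
\[
H^q\big(Z,\Omega^j_Z(\log E)(-E)\big)=0\qquad\text{for } j+q<n-d.
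\]
\end{lemma}

\begin{proof}
For every effective divisor $B$ supported on $E$, the inclusion
\[
\Omega^\bullet_Z(\log E)\subset\Omega^\bullet_Z(\log E)(B)
\]
is a quasi-isomorphism. To see this, let $E_1$ be a component with multiplicity $b\ge1$ in $B$ and local equation $x_1$. On the quotient of $\Omega^\bullet_Z(\log E)(B)$ by $\Omega^\bullet_Z(\log E)(B-E_1)$, contraction with $x_1\partial/\partial x_1$ is locally a homotopy between $-b\cdot\mathrm{id}$ and $0$. This quotient is therefore exact, and the claim follows by induction on $B$.

Take $B=k\varphi^*H$. For $k\gg0$, Serre vanishing on $\PP^\ell$ gives
\[
H^q\big(Z,\Omega^j_Z(\log E)(k\varphi^*H)\big)=H^0\big(\PP^\ell,R^q\varphi_*\Omega^j_Z(\log E)\otimes\O(kH)\big).
\]
If $q>d$, the coherent sheaf $R^q\varphi_*\Omega^j_Z(\log E)$ is supported on $H$, so the direct limit of these groups over $k$ is zero. It follows that $\HH^i(Z,\Omega^\bullet_Z(\log E))=0$ for $i>n+d$. By Theorem~\ref{thm:degeneration}, we get $H^q(Z,\Omega^j_Z(\log E))=0$ for $j+q>n+d$. The lemma is the Serre dual statement, since
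\[
\Omega^j_Z(\log E)^\vee\otimes K_Z\cong\Omega^{n-j}_Z(\log E)(-E).\qedhere
\]
\end{proof}

We now construct covers to which this applies. Roots are extracted in two stages so as to keep control of the fiber dimensions.

\begin{lemma}\label{lem:cover}
Let $X$ be a connected proper manifold of dimension $n$, and let $L$ be a line bundle with $\kappa(L)=\kappa\ge1$. There exist a generically finite projective surjection $\mu\colon Z\to X$ from a connected proper manifold, a morphism $\varphi\colon Z\to\PP^\ell$ and a hypersurface $H\subset \PP^\ell$ such that:
\begin{enumerate}[label={\upshape(\roman*)}]
\item $E=\varphi^{-1}(H)_{\mathrm{red}}$ is a simple normal crossing divisor;
\item the fibers of $\varphi$ over $\PP^\ell\setminus H$ have dimension at most $n-\kappa$;
\item there is a nonzero homomorphism $\tau\colon\mu^*L^{-1}\to\O_Z(-E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $m$ and a basis $\sigma_0,\dots,\sigma_\ell$ of $H^0(X,L^m)$ defining a meromorphic map with $\kappa$-dimensional image. Extract an $m$-th root of $\sigma_0$, pass to an irreducible component, and resolve its singularities and the base ideal. This gives $\mu_1\colon Z_1\to X$, a morphism $\varphi_1=[\sigma_0:\dots:\sigma_\ell]\colon Z_1\to\PP^\ell$, and a section $\tau_1$ of $\mu_1^*L$ with $\tau_1^m=\sigma_0$.

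The points over which $\varphi_1$ has fiber dimension greater than $n-\kappa$ form a proper Zariski closed subset of $\varphi_1(Z_1)$. Choose a homogeneous polynomial $h$ that is divisible by $x_0$, vanishes on this subset, and does not vanish identically on $\varphi_1(Z_1)$. Put $e=\deg h$ and $H=\{h=0\}$.

Let $Z_2$ be the normalization of an irreducible component of the cyclic cover
\[
\{\tau^{me}=h(\sigma_0,\dots,\sigma_\ell)\}
\]
in the total space of $\mu_1^*L$. Away from $\varphi_1^{-1}(H)$ the function $u=\varphi_1^*(h/x_0^e)$ is a unit, and the equation reads $(\tau/\tau_1)^{me}=u$. Thus $Z_2\to Z_1$ is finite \'etale over that open set.

Let $Z\to Z_2$ be a resolution that is an isomorphism away from the preimage of $H$ and turns this preimage into a simple normal crossing divisor. Then (i) and (ii) hold. The section $\tau$ vanishes along $E$ because its power $h(\sigma_0,\dots,\sigma_\ell)$ does. This gives (iii).
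\end{proof}

\begin{prop}\label{prop:multivalued}
A smooth complex projective variety $S$ of general type and of dimension $s\ge1$ carries no multivalued form without zeros.
\end{prop}

\begin{proof}
Suppose that $(Y,\pi,N,P,\xi)$ is one. Apply Lemma~\ref{lem:cover} to the big line bundle $\pi^*K_S$, and pull the data back to the resulting variety $Z$, keeping the same notation. We then have a nonzero map $\tau\colon\pi^*K_S^{-1}\to\O_Z(-E)$, and the morphism $\varphi$ has finite fibers away from $H$.

Choose a general $\Gamma\in|N^{s+1}|$, possibly empty. Then $\Gamma$ is smooth and $E+\Gamma$ has simple normal crossings. Let $\rho\colon Z'\to Z$ be the associated cyclic cover of degree $s+1$. For $1\le k\le s$, the sheaf $\Omega^j_Z(\log(E+\Gamma))\otimes N^{-k}$ is a direct summand of $\rho_*\Omega^j_{Z'}(\log\rho^*E)$, by the local computation of \cite[Lemma~3.16]{EV92}. Applying Lemma~\ref{lem:vanishing} to $Z'$ with $d=0$, we find
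\begin{equation}\label{eq:twisted}
H^q\big(Z,\Omega^j_Z(\log(E+\Gamma))(-E)\otimes N^{-k}\big)=0\qquad\text{for } j+q<s\text{ and }1\le k\le s.
\end{equation}

For $0\le j\le s$ set
\[
\mathcal A^j=\pi^*\big(\Omega^j_S\otimes K_S^{-1}\big)\otimes N(P)^{j-s},\qquad
\mathcal B^j=\Omega^j_Z(\log(E+\Gamma))(-E)\otimes N^{j-s}.
\]
Wedge product with $\xi$ makes $\mathcal A^\bullet$ a complex, which is exact because $\xi$ has no zeros. It also makes $\mathcal B^\bullet$ a complex, because the image of $\xi$ in $\Omega^1_Z\otimes N$ has no poles. Pullback of forms, the map $\tau$, and the inclusions $\O_Z((j-s)P)\subset\O_Z$ together define a morphism of complexes $\mathcal A^\bullet\to\mathcal B^\bullet$. We obtain a commutative square
\[
\begin{array}{ccc}
\HH^{s-1}(Z,\mathcal A^{\le s-1}) & \longrightarrow & H^0(Z,\mathcal A^s)=H^0(Z,\O_Z)\\[2pt]
\downarrow & & \downarrow\\[2pt]
\HH^{s-1}(Z,\mathcal B^{\le s-1}) & \longrightarrow & H^0(Z,\mathcal B^s),
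\end{array}
\]
where the superscript $\le s-1$ means that the last term is omitted.

The top arrow is an isomorphism since $\mathcal A^\bullet$ is exact. The lower left group vanishes by \eqref{eq:twisted}. So the right arrow is zero. But $\mathcal A^s\to\mathcal B^s$ is generically an isomorphism, since $\pi$ is generically \'etale and $\tau\ne0$. The image of $1$ is therefore nonzero, a contradiction.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:padic}]
It suffices to prove the statement about $L$, as the first one is the case $r=n$. We have $L\subset I^r$, so $a=r-g$ is nonnegative by Lemma~\ref{lem:EN}. Suppose that $\kappa=\kappa(L)>a$, and take $\mu\colon Z\to X$, $E$ and $\tau$ as in Lemma~\ref{lem:cover}.

By Lemma~\ref{lem:EN}, the inclusion $L\subset I^r$ defines a class
\[
\gamma\in H^0\big(Z,\mu^*(I^r\otimes L^{-1})\big)=\HH^a\big(Z,\mu^*(\cK\otimes L^{-1})\big).
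\]
Using the forms $\mu^*\omega_i$ in the formula for the differential of \eqref{eq:EN}, we get a complex $\cK_Z$ with terms
\[
\cK_Z^j=\Sym^{a-j}W\otimes\Omega^j_Z(\log E)(-E),\qquad 0\le j\le a.
\]
Consider the morphisms of complexes
\[
\mu^*(\cK\otimes L^{-1})\longrightarrow\cK_Z\longrightarrow\Omega^r_Z(\log E)(-E)[-a].
\]
The first is pullback of forms tensored with $\tau$, and the second is wedge product with $\mu^*\theta$. Their composite sends $\gamma$ to the $r$-form obtained by applying $\mu^*L\to\mu^*\Omega^r_X\to\Omega^r_Z$ to the section $\tau$. This form is nonzero because $\mu$ is generically \'etale.

On the other hand, $\HH^a(Z,\cK_Z)$ is filtered by subquotients of the groups
\[
\Sym^{a-j}W\otimes H^{a-j}\big(Z,\Omega^j_Z(\log E)(-E)\big).
\]
Since $a<\kappa$, they all vanish by Lemma~\ref{lem:vanishing} with $d=n-\kappa$. So $\gamma$ maps to zero, a contradiction.
\end{proof}

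\begin{remark}
The bound is attained by $A\times S$, where $S$ is smooth projective of general type and $A$ is an abeloid variety of dimension $g$, algebraic or not. For an arbitrary compact complex manifold, the one step of the proof that is unavailable is Theorem~\ref{thm:degeneration} for the pair $(Z,E)$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:fibers}]
We may assume that $\dim S\ge1$. Proposition~\ref{prop:multivalued} excludes case (ii) of Lemma~\ref{lem:polar}, so case (i) holds over a dense Zariski open set $U$. In particular $g\le n-\dim S$.

If equality holds, then over $U$ the $\omega_i$ form a frame of $\Omega^1_{X/S}$. The fibers thus have trivial tangent bundle, and $\bigcap_i\ker\omega_i$ is a holomorphic complement to $T_{X/S}$ in $T_X$. Local coordinate vector fields on $U$ therefore lift to holomorphic vector fields on their preimage in $X$. As $f$ is proper, composing the flows of these lifts trivializes $f$ locally over $U$.
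\end{proof}

For Theorem~\ref{thm:structure} we must show that the base is of general type. We use a theorem of Campana and P\u{a}un \cite[Thm.~7.11]{CP19}: \emph{if a positive tensor power of the cotangent bundle of a smooth projective variety $S$ contains a big line bundle, then $S$ is of general type.} The following Wronskian argument, which is modeled on the iterated Kodaira--Spencer maps of \cite{VZ01}, requires no Hodge structure.

\begin{lemma}\label{lem:wronskian}
Let $S$ be a smooth projective variety of dimension $s\ge1$, and let $M$ be a line subbundle of a flat bundle $(\cV,\nabla)$. If $M\otimes K_S^m$ is big for some $m\ge1$, then $S$ is of general type.
\end{lemma}

\begin{proof}
Let $\cV_k\subset\cV$ be the saturation of the subsheaf generated by the derivatives of order at most $k$ of local sections of $M$. Put $\cV_{-1}=0$, and let $r_k$ be the rank of the torsion-free sheaf $Q_k=\cV_k/\cV_{k-1}$. The chain stabilizes at a subsheaf $\cV_\infty$ of rank $R=\sum_k r_k$. This subsheaf is preserved by $\nabla$, so it is a flat bundle and $\det\cV_\infty$ is numerically trivial.

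The symbol maps $\Sym^kT_S\otimes M\to Q_k$ are $\O_S$-linear and generically surjective. Taking exterior powers and multiplying over $k$, we get a nonzero map
\[
M^R\otimes(\det\cV_\infty)^{-1}\longrightarrow\bigotimes_k\textstyle\bigwedge^{r_k}\Sym^k\Omega^1_S.
\]
Tensor it with $K_S^{mR}\subset(\Omega^1_S)^{\otimes smR}$. This embeds the big line bundle $(M\otimes K_S^m)^R\otimes(\det\cV_\infty)^{-1}$ in a positive tensor power of $\Omega^1_S$, and the theorem of Campana and P\u{a}un applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Put $s=\dim S=\kappa(X)$ and $d=n-s$. Let $M=L\otimes K_S^{-m}$, so that $K_{X/S}^m\cong f^*M$. We first embed $M$ in a flat bundle.

Let $u$ be a frame of $M$ on a ball $B\subset S$. The local $m$-th roots of $f^*u$ span a rank one local system $\LL_u\subset K_{X/S}$ on $f^{-1}(B)$, whose monodromy consists of $m$-th roots of unity. The tautological section of $K_{X/S}\otimes_{\C}\LL_u^{\vee}$ is a relative holomorphic $d$-form with coefficients in $\LL_u^\vee$. Its fiberwise cohomology class is a holomorphic section $\eta_u$ of the flat bundle
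\[
\cV_u=R^df_*\LL_u^\vee\otimes\O_B.
\]
This section has no zeros. Indeed, the wedge product of a nonzero holomorphic top form with unitary coefficients and its conjugate has nonzero integral, so by Stokes' theorem the form is not exact.

Suppose $u$ is replaced by $vu$ for a unit $v$. A choice of $v^{1/m}$ identifies $\LL_{vu}$ with $\LL_u$, and under this identification $\eta_{vu}=v^{1/m}\eta_u$. The choice is unique up to an $m$-th root of unity. Hence the bundles $\cV_u^{\otimes m}$ glue to a flat bundle $\cV$ on $S$, and $u\mapsto\eta_u^{\otimes m}$ makes $M$ a line subbundle of $\cV$. By Lemma~\ref{lem:wronskian}, $S$ is of general type or a point. Theorem~\ref{thm:fibers} now gives $\kappa(X)=s\le n-g$.

Assume that $d=g$, and let $U$ be as in Theorem~\ref{thm:fibers}. The form $\theta=\omega_1\wedge\dots\wedge\omega_g$ induces a section of $K_{X/S}$ without zeros over $U$. Its $m$-th power is $f^*t$ for a nonzero section $t$ of $M$.

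Over a small ball $B\subset U$ we have $f^{-1}(B)\cong F\times B$, with $K_F$ trivial. If $u$ is the $m$-th power of a volume form pulled back from $F$, then $\eta_u$ is a flat section. So the connection of $\cV$ preserves $M$ over $U$, and by continuity over all of $S$. It follows that $M$ is numerically trivial, and therefore $t$ has no zeros.

Thus the $\omega_i$ form a frame of $\Omega^1_{X/S}$ on all of $X$, and $f$ is locally trivial as in the proof of Theorem~\ref{thm:fibers}. Let $v_1,\dots,v_g$ be the dual frame of $T_{X/S}$. The coefficients of $[v_i,v_j]$ in this frame are holomorphic functions on $X$, hence constant. So the $v_i$ span a $g$-dimensional Lie algebra. As $X$ is compact, they integrate to a locally free action of the corresponding simply connected complex Lie group. Each orbit is open in a fiber of $f$, and the fibers are connected, so the orbits are the fibers.
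\end{proof}

We end with two examples that show the limits of these structure statements.

\begin{example}
In contrast with \cite{CCH25}, the manifold in Theorem~\ref{thm:structure} need not become a product on a finite \'etale cover, even bimeromorphically. The Iwasawa manifold $I$ is a principal bundle of elliptic curves over an abelian surface $A$. It carries the form $\omega=dz-x\,dy$, which has no zeros along the fibers.

Let $S\to A$ be a double cover branched along a smooth ample divisor, and put $X=S\times_AI$. Then $K_X$ is the pullback of the ample bundle $K_S$, and $\omega$ has no zeros on $X$. So equality holds in Theorem~\ref{thm:structure} with $n=3$ and $g=1$. Since $d\omega\neq0$, no finite \'etale cover of $X$ is bimeromorphic to the product of an elliptic curve and a projective surface. Nonabelian groups also occur, for instance on $S\times(\mathrm{SL}_2(\C)/\Lambda)$ with $\Lambda$ a cocompact lattice.
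\end{example}

\begin{example}
In Theorem~\ref{thm:fibers} one cannot always take $U=S$. Let $S$ be the symmetric square of a bielliptic curve of genus at least $3$. It is of general type, and it contains an elliptic curve $C$ on which some $\alpha\in H^0(S,\Omega^1_S)$ is nonzero. Let $T$ be an elliptic curve with invariant form $dt$, and let $X$ be the blowup of $T\times S$ along $\{0\}\times C$. The form $dt+\alpha$ has no zeros on $T\times S$, and neither does its restriction to the center, so it has no zeros on $X$. However, the fibers of $X\to S$ over $C$ are reducible.
\end{example}

\end{document}
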